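\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Symp}{\operatorname{Symp}}

\title{Degenerations of canonically polarized threefolds and their symplectic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The monodromy of a family of curves over a punctured disk decides whether the family can be completed by a smooth fiber. For threefolds the monodromy diffeomorphism no longer does. In this article we show that the monodromy symplectomorphism does: a degeneration of threefolds with ample canonical bundle has a smooth stable limit if and only if its monodromy has finite order in the symplectic mapping class group. Nothing is assumed about the singularities of the limit. We read the discrepancies of a semistable model from the Floer complex of the monodromy, use them to build a simultaneous partial resolution, and exclude the remaining singularities with the associativity of quantum cohomology.
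\end{abstract}
\maketitle

\section{Introduction}

Kodaira's list of singular elliptic fibers \cite{Kodaira} shows that, apart from multiple fibers, a singular fiber always has nontrivial monodromy. In genus at least two the analogous statement holds once the monodromy is taken in the mapping class group, see \cite{MM}. The \emph{filling-in problem} asks whether monodromy is the only obstruction to inserting a smooth central fiber when the fibers have higher dimension.

We work in the following setting. A \emph{degeneration} is a smooth projective family $\cX^*\to\Delta^*$ of connected threefolds with ample canonical bundle, obtained by restricting an algebraic family over a curve to a small disk around a puncture. It \emph{fills in} if it extends to a smooth family over $\Delta$ whose central fiber also has ample canonical bundle. A fiber $X$ carries a K\"ahler form in the class $c_1(K_X)$, unique up to symplectic isotopy. Parallel transport around the puncture gives the \emph{symplectic monodromy}, an element of $\pi_0\Symp(X)$ defined up to conjugacy.

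The coarser versions of the monodromy are known to be insufficient. Friedman \cite{Friedman} found a family of quintic surfaces with trivial monodromy on homology and no smooth filling. Morgan \cite{Morgan} and Voisin \cite{Voisin} showed that in higher even dimensions the monodromy diffeomorphism can have finite order without a smooth filling, and Wang \cite{Wang} gave such examples of threefolds. For surfaces the smooth monodromy has recently been studied in \cite{KLMM,YZ}.

The symplectic monodromy sees more. Seidel \cite{Seidel} showed that the square of the Dehn twist at a node of a surface, which is smoothly trivial, is often symplectically nontrivial. His invariant is Floer cohomology as a module over quantum cohomology. Tonkonog \cite{Tonkonog} proved that Dehn twists have infinite order in many projective hypersurfaces. For Milnor fibers of isolated hypersurface singularities, McLean \cite{McLean} and Fern\'andez de Bobadilla and Pe\l ka \cite{dBP} related the Floer cohomology of the monodromy to the discrepancies of a resolution. Each of these results starts from a given kind of singularity. The stable limit of a degeneration, however, may be reducible, non-normal or non-Gorenstein, and its singularities are not classified.

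In this paper we combine the module structure used by Seidel with McLean's relation between degrees and discrepancies, and we solve the symplectic filling-in problem for canonically polarized threefolds.

\begin{theorem}\label{thm:main}
A degeneration of canonically polarized threefolds fills in after a finite base change if and only if its symplectic monodromy has finite order.
\end{theorem}

\begin{remark}
The symplectic $8$-manifolds in the proof need not be semipositive, so our curve counts are virtual counts. We take this machinery from the literature and list the properties we use in Section~\ref{sec:floer}. We treat only the canonical symplectic form. Dimension three is essential in Section~\ref{sec:smoothings}, where we use that a smoothable terminal singularity is a hypersurface singularity. In dimension four this fails for the cone over the quintic del Pezzo threefold.
\end{remark}

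\begin{corollary}\label{cor:order}
A degeneration of canonically polarized threefolds fills in if and only if its symplectic monodromy is trivial. Hence the order of the monodromy is the least degree of a base change after which the degeneration fills in.
\end{corollary}

\noindent\textbf{Connections to symplectic mapping class groups.}
Read in the other direction, Theorem~\ref{thm:main} is a source of symplectomorphisms. Every one-parameter smoothing of a singular stable threefold gives an element of infinite order in $\pi_0\Symp(X)$. So this group is infinite whenever $X$ lies on a noncompact component of the moduli space of canonically polarized manifolds. When the smooth monodromy has finite order, a power of this element is smoothly trivial and still has infinite symplectic order.

\section{Outline and proofs}

The proof of Theorem~\ref{thm:main} excludes one class of singularities at a time. We assemble it here and carry out the steps afterwards.

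Section~\ref{sec:background} collects the symplectic and algebraic background. In Section~\ref{sec:resolutions} we put the monodromy of a semistable resolution in a normal form. We treat limits that are not canonical in Section~\ref{sec:first}, limits with crepant divisors in Section~\ref{sec:crepant}, and what remains in Section~\ref{sec:smoothings}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A family that fills in has trivial symplectic monodromy, which gives one direction. Conversely, make a base change so that the monodromy is trivial and the stable model $\cX$ and the resolution $\cY$ of Section~\ref{sec:algebra} exist. By Proposition~\ref{prop:canonical}, the central fiber $X_0$ of $\cX$ is normal with canonical singularities. By Proposition~\ref{prop:small}, there is a small modification $\cX^+\to\cX$ with terminal central fiber $X_0^+$, and $\cX^+=\cX$ if $X_0$ is terminal. By Proposition~\ref{prop:smooth}, $X_0^+$ is smooth and the crepant map $X_0^+\to X_0$ contracts no divisor. So $X_0$ is terminal, and $X_0=X_0^+$ is smooth.
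\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Suppose that the monodromy is trivial. By Theorem~\ref{thm:main}, some cyclic base change fills in. The filling is unique, so the deck group acts on it. Let $g$ be the action of a generator on the central fiber. For an invariant K\"ahler form in the canonical class, $g^{\pm1}$ represents the original monodromy. Lemma~\ref{lem:flux} applies to the mapping torus of $g$, as one checks on a finite cover, so $g$ is Hamiltonian. Atallah and Shelukhin \cite{AS} proved that a closed negative monotone symplectic manifold has no nontrivial Hamiltonian diffeomorphism of finite order. So $g$ is the identity, and the quotient by the deck group fills in the original family. The converse is clear.
\end{proof}

\section{Background}\label{sec:background}

Cohomology has rational coefficients unless stated otherwise, and we shrink $\Delta$ freely.

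\subsection{Symplectic monodromy}
Let $\theta\colon\Sigma\to S^1$ be a bundle with fiber $X$, and let $\Omega$ be a closed $2$-form that is symplectic on the fibers. The kernel of $\Omega$ is spanned by a vector field $\xi$ with $d\theta(\xi)=1$, and its return map is a symplectomorphism of $X$. By Moser's theorem, the conjugacy class of this map in $\pi_0\Symp(X)$ is unchanged by deformations that fix $[\Omega|_X]$. An \emph{orbit} is a closed trajectory of $\xi$ that goes around $S^1$ once.

\begin{lemma}\label{lem:flux}
Suppose that $[\Omega]=-c_1(\ker d\theta)$ and that the return map is symplectically isotopic to the identity. Then $\Sigma\cong X\times S^1$, and $\Omega$ extends to a closed, fiberwise symplectic form on $X\times D^2$. In particular the return map is Hamiltonian.
\end{lemma}

\begin{proof}
In a symplectic trivialization, $c_1(\ker d\theta)$ is pulled back from $X$. So is $[\Omega]$, which says that the isotopy generated by $\xi$ has zero flux. It is therefore homotopic, with fixed ends, to a Hamiltonian isotopy \cite[Chapter 10]{MS}. In the new trivialization $\Omega=\Omega|_X+d(G\,d\theta)$ for a function $G$, and we cut off $G$ on the disk.
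\end{proof}

We call such an extension over $X\times D^2$ a \emph{cap}.

\subsection{Fillings and Floer cohomology}\label{sec:floer}
A \emph{filling} is a compact symplectic $8$-manifold $(W,\Omega)$ whose boundary is a bundle $\Sigma$ as above, oriented by $d\theta\wedge\Omega^3$, with nondegenerate orbits. We complete it by an end $[0,\infty)\times\Sigma$ with the form $\Omega|_\Sigma+d(a(s)\,d\theta)$, where $a$ is increasing and very small. We use a tame almost complex structure which on the end is translation invariant, preserves the fibers and sends $\partial_s$ to $\xi$.

A \emph{cylinder from $x$ to $y$} is a Floer trajectory in $\mathbb R\times\Sigma$ asymptotic to the orbit $x$ at $-\infty$ and to $y$ at $+\infty$. Its index is taken before dividing by translation. A \emph{plane} is a holomorphic plane in the completed filling, asymptotic to an orbit. Both terms include broken curves and curves with sphere bubbles. The \emph{area} of a curve is the integral of $\Omega$.

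A plane solves Floer's equation on the end and the Cauchy--Riemann equation on the compact part. It degenerates only by Floer breaking and sphere bubbling, just as the planes of \cite{PSS} do. We count all these curves virtually over $\QQ$, as in \cite{FO,LT,Pardon,FOOO}, with weight $T^{\mathrm{area}}$ in the Novikov field. We use the following standard properties. See \cite{Seidel} for the same structure when the fibers have dimension four.

\begin{enumerate}[label=(F\arabic*)]
\item A count is zero if the compactified moduli space is empty. It is the usual signed count if that space consists of regular unbroken curves without bubbles.
\item The orbits generate a complex $CF$ with cohomology $HF$. The coefficient of $y$ in $\partial x$ counts cylinders of index $1$ from $x$ to $y$. A class $c\in H^m(X)$ acts by a chain map $c\,\cap$ that counts cylinders of index $m$ through a cycle dual to $c$.
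\item The planes of index $0$ define a cycle in $CF$. So do those with prescribed intersection numbers with compact cycles in the interior of $W$.
\item If $\Sigma$ has a cap, then $HF$ is free of rank one over the quantum cohomology of $X$. The functional $\ev$ that counts sections of the cap through a point is the component in $H^0(X)$.
\item Let $Z$ be the union of $W$ and the cap, with a large area form added on $D^2$. Up to a power of $T$, the value of $\ev$ on the cycle of all planes is $\sum_\beta\langle\pt\rangle_\beta T^{\Omega(\beta)}$. Here $\langle\pt\rangle_\beta$ is the genus zero Gromov--Witten invariant of $Z$, and $\beta$ runs over the classes that meet a fiber once.
\end{enumerate}

On our threefolds $X$, simple holomorphic spheres have expected dimension $2c_1<0$. So a generic almost complex structure has no spheres, and the quantum product is the cup product. By (F4), \emph{a functional on $HF$ that vanishes on $H^{>0}(X)\cap HF$ is a multiple of $\ev$.} When the index bounds the area, all sums are finite, and we put $T=1$ and work over $\QQ$.

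\subsection{Algebraic preliminaries}\label{sec:algebra}
We follow the terminology of \cite{KM}. After a base change, a degeneration extends to its \emph{stable model} $t\colon\cX\to\Delta$. The space $\cX$ is normal, $K_\cX$ is relatively ample, the central fiber $X_0$ is reduced and $(\cX,X_0)$ is log canonical. This model is unique and commutes with base change \cite{KSB,Kollar}.

After a further base change, semistable reduction \cite{KKMS} gives a resolution $p\colon\cY\to\cX$ with the following properties. It is an isomorphism away from $\Sing X_0$. The central fiber $Y_0=\sum E_i$ is reduced with simple normal crossings. Some integral divisor $-\sum b_iE_i$ is $p$-ample. After subdividing the dual complex once more, each $E_i\cap E_j$ is connected. We write
\[
K_\cY=p^*K_\cX+\sum a_iE_i .
\]
Since $Y_0=p^*X_0$, the number $a_i$ is the log discrepancy of $E_i$ for $(\cX,X_0)$, so $a_i\ge0$. We let $E_0$ be the strict transform of a component of $X_0$, so that $a_0=0$, and put $E_0^\circ=E_0\setminus\bigcup_{i\neq0}E_i$.

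We also need four known results.
\begin{enumerate}[label=(A\arabic*)]
\item If the monodromy acts trivially on cohomology, then $H^*(\cY)\to H^*(X)$ is onto \cite{Clemens}.
\item On a klt complex space, the algebra of reflexive powers of a rank one reflexive sheaf is locally finitely generated \cite{Fujino}.
\item A terminal threefold singularity that has a smoothing is an isolated hypersurface singularity \cite[\S6]{KSB}, \cite[(6.4)]{Reid}.
\item Consider a smooth family of surfaces over a disk, and an ADE configuration of $(-2)$-curves in its central fiber near which the other fibers contain no compact curves. A small deformation of a neighborhood replaces the configuration by disjoint $(-1,-1)$-curves, at least one in the class of each positive root. So its genus zero Gromov--Witten contributions are nonnegative, and positive for the class of each component \cite{BKL}.
\end{enumerate}

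\section{Resolutions}\label{sec:resolutions}

In this section we turn $\cY$ into a filling whose orbits we know. The dynamics is that of \cite{McLean,dBP}. In addition we have to control areas inside the filling.

Fix $N$ with $NK_\cX$ Cartier. Let $\omega_K$ be a K\"ahler form on $\cX$ in the class $K_\cX$, restricted from some $\mathbb P^m\times\Delta$. For small $\epsilon>0$ there is a K\"ahler form $\omega$ on $\cY$ with
\[
[\omega]=p^*K_\cX-\epsilon\sum b_iE_i,\qquad \epsilon|b_i-b_j|<\frac1{2N}.
\]
Choose a point $o_i\in E_i$ on no other component, and holomorphic coordinates $(z,t)\in\CC^3\times\CC$ around it. By cutting off the higher order terms of a potential, we may assume that for $|z|\le R$ and small $t$ the form $\omega$ is the standard form on $\CC^3$ plus an area form in $t$. Put $\hbar=\pi R^2/2$, and fix $0<\eta<\min(\epsilon,\hbar,1/2N)$.

\begin{proposition}\label{prop:model}
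There is a filling $(W,\Omega)$ whose return map represents the symplectic monodromy, such that $W$ is a regular neighborhood of $Y_0$, $\Omega=\omega$ near $Y_0$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each orbit $x$ has a \emph{type} $i$ and bounds a disk $D_x$ in the completion, with $D_x\cdot E_l=\delta_{il}$ and area in $(0,\eta)$. The index $|x|$ of planes in the class of $D_x$ satisfies $0\le|x|\le6$.
\item For each $i$ there is an orbit $x_i$ of type $i$ with $|x_i|=0$ such that $D_{x_i}$ is a regular plane. Every other plane asymptotic to $x_i$ has area at least $\hbar$. This stays true if the filling is changed outside the tube $\cT_i=\{|z|\le R\}$ around $D_{x_i}$.
\item Consider the orbits of type $0$ and the cylinders $u$ between them for which $D_x+u-D_y$ has area zero. They form a complex $M$, graded by $|x|$, with $H^*(M)\cong H^*(E_0^\circ)$. A class in $H^*(X)$ acts by cup product with its restriction to a copy of $E_0^\circ$ in $X$, which is homotopic to $E_0^\circ$ in $\cY$.
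\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{An invariant form.}
By \cite[Theorem 5.7]{Clemens}, each $E_i$ has a tubular neighborhood $U_i$, identified with a disk bundle in its normal bundle, with the following properties. Let $r_i$ be the radius and $m_i^\lambda$ the multiplication by $\lambda\in\CC$, $|\lambda|\le1$. Then the maps $m_i^\lambda$ commute on overlaps, $m_i^\lambda$ preserves $r_j$ for $j\ne i$, and $t\circ m_i^\lambda=\lambda t$. We may take $m_i^\lambda(z,t)=(z,\lambda t)$ and $r_i=|t|$ in the coordinates at $o_i$. Let $\xi_i$ generate the rotation of $U_i$.

For small $\rho$, let $c_i$ be the map that multiplies by $\lambda(r_i/\rho)$ in $U_i$, where $\lambda$ is a fixed function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $c$ be the composite of the $c_i$. Choose a unitary connection form $\alpha_i$ on $U_i\setminus E_i$, equal to $d\arg t$ in the coordinates at $o_i$. Pull it back by the $c_j$, $j\ne i$, for one fixed value $\rho_0$ of $\rho$. It then becomes basic for $\xi_j$ on $\{r_j\le\rho_0\}$.

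Now let $L$ be large and $\rho\le\rho_0$. Choose a function $\mu$ with $\mu'(r)=Lr$ for $r\le2\rho$, with $0\le\mu'(r)\le Lr$ everywhere, and with $\mu=0$ for $r\ge3\rho$. Put
\[
\omega'=c^*\omega+\sum_i d\bigl(\mu(r_i)\alpha_i\bigr).
\]
This form is smooth. It is cohomologous to $\omega$ because $\sum E_i$ is null-homologous. On $\{r_i\le\rho\}$ it satisfies
\begin{equation}\label{eq:moment}
\iota_{\xi_i}\omega'=-Lr_i\,dr_i .
\end{equation}

We check that $\omega'$ tames the complex structure $J$. For a unit vector $v$, let $v_i$ be its component along the fiber of $U_i$. Let $S=\sum|v_i|^2$, summed over those $i$ with $r_i\le2\rho$. In a polydisk chart, $dc(v)=v+O(\sqrt S+\rho)$. Also $(r_i\,dr_i\wedge\alpha_i)(v,Jv)=|v_i|^2+O(r_i)$. Hence
\[
\omega'(v,Jv)\ \ge\ 1-C\sqrt S+LS-C(1+L)\rho
\]
with $C$ independent of $L$ and $\rho$. This is positive if we take first $L$ large and then $\rho$ small.

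\smallskip\noindent\textbf{The boundary.}
Choose $h$ with $h(r)=\log r$ near $0$, $h'>0$ on $(0,\rho)$ and $h=0$ on $[\rho,\infty)$. Put $H=\sum h(r_i)$. The function $g=H-\log|t|$ is smooth across $Y_0$. Since $|dt/t|\to\infty$ at $Y_0$, the fibers of $te^{sg}$ over small values are nearly complex, uniformly for $s\in[0,1]$. They are therefore symplectic for all convex combinations of $\omega$ and $\omega'$. So for small $r$ the hypersurface
\[
\Sigma=\{H=\log r\},\qquad\theta=\arg t,
\]
with the form $\omega'$, has the symplectic monodromy as its return map. It bounds a regular neighborhood $W$ of $Y_0$.

By \eqref{eq:moment}, the characteristic field is $\xi=\sum w_i\xi_i$. Here the $w_i\ge0$ are proportional to $h'(r_i)/r_i$ and have sum $1$. They are constant along trajectories, and the torus actions are free off $Y_0$. So a trajectory closes up after one turn exactly when one $w_i$ equals $1$. The fixed set of the return map is thus the disjoint union of the regions $B_i=\{r_j\ge\rho\text{ for all }j\ne i\}$. The orbits through $B_i$ bound normal disks to $E_i$ of radius $r$. Along them $\xi-\xi_i$ vanishes to infinite order. So the linearized flow is the identity in a trivialization that extends over the disk.

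\smallskip\noindent\textbf{The interior.}
Write $\omega'=\omega+d\gamma$, with $\gamma$ pulled back from $\Delta$ on the tubes $|z|\le R$. Let $\chi(t)\in[0,1]$ vanish near $t=0$ and equal $1$ near $\Sigma$. Put
\[
\Omega=\omega+d(\chi\gamma)+C'\,d\chi\wedge d^c\chi,\qquad d^c\chi=-d\chi\circ J .
\]
By the Cauchy--Schwarz inequality, $\Omega$ tames $J$ for a constant $C'$ that does not depend on $\chi$. A point has capacity zero, so we can make $\int d\chi\wedge d^c\chi$ as small as we like. Taking $r$ small as well, the normal disks have area less than $\eta/2$.

Next attach a thin collar $[0,1]\times\Sigma$ with the form $\omega'|_\Sigma+d((a(s)+b(s)G)\,d\theta)$. Here $a$ is increasing and very small, $b$ is nondecreasing from $0$ to $1$, and $G$ is a much smaller function on $\Sigma$. We take $G=\nu|z|^2/2$ on the tubes, with $0<\nu<1/2$, and generic elsewhere. We keep the names $W$, $\Sigma$ and $\Omega$. The new orbits are nondegenerate and close to the old ones, and their linearized flows are close to the identity. Their Conley--Zehnder indices therefore lie in $[-3,3]$. This proves (i).

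\smallskip\noindent\textbf{The tubes.}
Let $x_i$ be the orbit $z=0$ in $\cT_i$. Extend the complex structure of the tube over the collar and the end by declaring $e^{s+\sqrt{-1}\theta}$ and $\zeta=z\exp(-\nu\int_0^sb)$ to be holomorphic, where $b=1$ on the end. Then $\log|z|$ is plurisubharmonic, and $\Omega$ is $\frac14dd^c|z|^2$ plus an area form of the base. The condition $z\to0$ at infinity means that $\zeta$ vanishes there. So the normal operator of the plane $z=0$ is the Dolbeault operator of $\mathcal O_{\mathbb P^1}(-1)^3$, and this plane is regular of index $0$.

Any other plane asymptotic to $x_i$ has a component on which $z\not\equiv0$ and which has either a zero of $z$ or a positive puncture at $x_i$. Let $P$ be the connected piece of this component in $\{|z|\le R'\}$ that contains this point, for a regular value $R'<R$. The subharmonic function $\log|z|$ has flux at least $2\pi$ out of a zero. It has flux at least $2\pi(1-\nu)$ out of the positive puncture, and nonnegative flux out of a negative one. So
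\[
\int_P\tfrac14dd^c|z|^2=\frac{R'^2}2\int_{\partial P}d^c\log|z|\ \ge\ \frac{\pi R'^2}{2}.
\]
Letting $R'\to R$ proves (ii).

\smallskip\noindent\textbf{The main component.}
The areas of the cylinders in (iii) tend to $0$ with $G$. So these cylinders stay near $B_0$ and have no bubbles, and they are regular for a generic almost complex structure. Thus $M$ is the local Floer complex of $B_0$. The action of $\xi_0$ trivializes $\Sigma$ near $B_0$. In this trivialization the unperturbed flow is that of the autonomous Hamiltonian $Lr_0^2/2$. Its critical set is its minimum $B_0$, and its Hessian vanishes there. Hence local Floer cohomology with its cap action agrees with local Morse cohomology with its cup action \cite{Floer,Pozniak}; compare \cite{Seidel,dBP}. For a minimum this is $H^*(B_0)$, and $B_0$ projects to a deformation retract of $E_0^\circ$.
\end{proof}

\section{First case: limits that are not canonical}\label{sec:first}

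From now on the symplectic monodromy is trivial, so that $\Sigma$ has a cap by Lemma~\ref{lem:flux}. We give an orbit $x$ of type $i$ the \emph{degree}
\[
d(x)=|x|+2a_i\ \ge0 .
\]

\begin{lemma}\label{lem:degree}
Let $y$ be an orbit of type $j$. Let $u$ be either a cylinder from an orbit $x$ of type $i$ to $y$, or a plane asymptotic to $y$ with $u\cdot E_l=\delta_{il}$ for all $l$. Let $A$ be the closed class $D_x+u-D_y$ or $u-D_y$ respectively, and put $k=p^*K_\cX\cdot A$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $k\ge0$, and if $k=0$ then $b_j\ge b_i$;
\item $k+a_i-a_j$ is an integer;
\item the index of $u$ is $d(y)-d(x)-2k$ for a cylinder and $d(y)-2a_i-2k$ for a plane.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $A\cdot E_l=\delta_{il}-\delta_{jl}$. So the area of $u$ differs from $k+\epsilon(b_j-b_i)$ by less than $\eta$. The area is nonnegative and $k\in\frac1N\ZZ$, so (i) follows from our choice of $\epsilon$ and $\eta$. Also $K_\cY\cdot A=k+a_i-a_j$, which gives (ii). The index is $|y|-|x|-2K_\cY\cdot A$ for a cylinder and $|y|-2K_\cY\cdot A$ for a plane, which gives (iii).
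\end{proof}

In particular the index bounds the area, and we put $T=1$ in this section and the next. Let $\sigma_i\in CF$ be the cycle that counts planes with $u\cdot E_l=\delta_{il}$. Let $\ell_j\colon CF\to\QQ$ be the coefficient of $x_j$.

\begin{lemma}\label{lem:matrix}
Every principal submatrix of the matrix $(\ell_j(\sigma_i))$ is invertible.
\end{lemma}

\begin{proof}
A plane that contributes to $\ell_j(\sigma_i)$ has $a_j=a_i+k$. So $(a_j,b_j)\ge(a_i,b_i)$ in the lexicographic order. If equality holds, the plane has area less than $\eta<\hbar$. By Proposition~\ref{prop:model}(ii) it is then $D_{x_j}$, and $i=j$. The matrix is therefore triangular, with diagonal entries $\pm1$.
\end{proof}

\begin{proposition}\label{prop:canonical}
We have $a_j\ge1$ for all $j\neq0$. The variety $X_0$ is normal and has canonical singularities.
\end{proposition}

\begin{proof}
Suppose that $a_j<1$, and consider a cylinder from $x$ to $x_j$. The integer $k+a_i-a_j$ is greater than $-1$, so it is nonnegative. The index $-|x|-2(k+a_i-a_j)$ is then at most $0$. Hence $\ell_j$ vanishes on boundaries and on cap products with classes of positive degree. It follows that $\ell_j$ is a multiple of $\ev$ on $HF$. By Lemma~\ref{lem:matrix}, the functionals $\ell_j$ with $a_j<1$ are linearly independent on $HF$. So there is only one of them, namely $\ell_0$.

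Thus $X_0$ is irreducible and $(\cX,X_0)$ is plt, so $X_0$ is normal \cite[Proposition 5.51]{KM}. Adjunction gives
\begin{equation}\label{eq:adjunction}
K_{E_0}=p^*K_{X_0}+\sum_{j\ne0}(a_j-1)\,E_j|_{E_0},
\end{equation}
so $X_0$ is canonical.
\end{proof}

\section{Crepant divisors}\label{sec:crepant}

All $E_j$ with $j\ne0$ are now exceptional. By the negativity lemma \cite[Lemma 3.39]{KM}, $b_j>b_0$ for these $j$, and their union is the exceptional locus of $p$. So $E_0^\circ$ is the smooth locus of $X_0$. Put
\[
V=\ker\bigl(H^2(X)\to H^2(E_0^\circ)\bigr).
\]

\begin{lemma}\label{lem:rank}
The number of crepant exceptional divisors over $X_0$ is at most $\dim V$.
\end{lemma}

\begin{proof}
Every crepant divisor appears on the resolution $E_0$. By \eqref{eq:adjunction} it is $E_0\cap E_j$ for some $j$ in $I=\{j:a_j=1\}$. So it suffices to prove that $|I|\le\dim V$.

By Lemma~\ref{lem:degree}, the orbits of degree greater than $2$ span a subcomplex of $CF$ that is preserved by cap products. Let $Q$ be the quotient. It is generated by the orbits of type $0$ with $|x|\le2$ and, in degree $2$, by the orbits of type $j\in I$ with $|x|=0$. For cylinders between these orbits $k$ is an integer. So on $Q$ the differential has degree exactly $1$, and a class in $H^m(X)$ with $m>0$ acts with degree exactly $m$. Only cylinders with $k=0$ contribute. Since $b_j>b_0$, none of them runs from type $j\ne0$ to type $0$. Hence deleting the orbits of nonzero type is a chain map $Q\to M/M^{>2}$. It commutes with cap products and is bijective in degrees $0$ and $1$.

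Let $e\in Q^0$ be the degree zero part of $\sigma_0$. It is a nonzero cycle, so it represents a nonzero multiple of $1\in H^0(E_0^\circ)$. For $j\in I$, Lemma~\ref{lem:degree} shows that the image $\bar\sigma_j$ of $\sigma_j$ in $Q$ has degree $2$ and contains no orbit of type $0$.

Since $\ell_0(\sigma_0)\neq0$, the class of $\sigma_0$ generates $HF$ over $H^*(X)$. For $j\in I$, write $[\sigma_j]=c_j\cap[\sigma_0]$. The component of $c_j$ in $H^0(X)$ vanishes because $\ell_0(\sigma_j)=0$. If $v_j$ is its component in $H^2(X)$, then
\[
[\bar\sigma_j]=v_j\cap[e]\quad\text{in }H^2(Q).
\]
Mapping to $M/M^{>2}$ and using Proposition~\ref{prop:model}(iii), we find that $v_j\in V$.

Suppose that $\sum\lambda_jv_j=0$. Then $\sum\lambda_j\bar\sigma_j=\partial w$ for some $w\in Q^1$, and $w$ is a cycle in $M$. As $X_0$ has rational singularities, $H^1(\cX)=H^1(X_0)\to H^1(E_0^\circ)$ is onto. Hence so is $H^1(X)\to H^1(E_0^\circ)$. Therefore $w=v\cap e+\partial w'$ with $v\in H^1(X)$ and $w'\in Q^0$. This is a cycle in $Q$, so $\sum\lambda_j\bar\sigma_j=0$. By Lemma~\ref{lem:matrix} all $\lambda_j$ vanish. Thus the $v_j$ are linearly independent.
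\end{proof}

We use these classes to extract the crepant divisors. As in the simultaneous resolution of Du Val singularities, the result need not be projective. We call a cohomology class \emph{relatively ample} if, locally over the target, it is a positive multiple of the class of a relatively ample line bundle.

\begin{proposition}\label{prop:small}
There is a small proper modification $\pi\colon\cX^+\to\cX$ of normal complex spaces, with a relatively ample class $\kappa\in H^2(\cX^+)$, such that the central fiber $X_0^+$ is terminal and crepant over $X_0$. It is an isomorphism away from $\Sing X_0$, and it is the identity if $X_0$ is terminal.
\end{proposition}

\begin{proof}
We may assume that $X_0$ is not terminal. We first arrange that $H^2(\cX^+)\to H^2(X)$ is onto. Let $\cX'$ be a small modification with a relatively ample class, starting with $\cX$ itself. It is klt, so it has rational singularities. Suppose that $v\in H^2(X)$ does not extend to $\cX'$. By (A1) it extends to a common resolution $\mathcal Z$ of $\cX'$ and $\cY$.

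Over a Stein open set of $\cX'$ we have $H^1(\mathcal O_{\mathcal Z})=H^2(\mathcal O_{\mathcal Z})=0$. So there an integral multiple of $v$ is the class of a unique line bundle. Its direct image determines a rank one reflexive sheaf. By (A2), the Proj of the algebra of its reflexive powers is a small modification. These modifications glue to $\cX''\to\cX'$. On a common resolution, the pullbacks of the tautological bundles differ from a multiple of $v$ by one globally defined exceptional divisor. The corrected class is locally trivial over $\cX''$. Since $\cX''$ has rational singularities, the Leray spectral sequence shows that it descends to $\cX''$. So $v$ extends to a class on $\cX''$ that is ample over $\cX'$. Adding a large multiple of the previous class gives one that is ample over $\cX$. After at most $b_2(X)$ steps we obtain $\cX^+$.

The pair $(\cX^+,X_0^+)$ is crepant over $(\cX,X_0)$. So $X_0^+$ is normal and canonical, and crepant over $X_0$. Let $n$ be the number of divisors contracted by $X_0^+\to X_0$. The kernel of $H^2(X_0^+)\to H^2(E_0^\circ)$ maps onto $V$. Pullback to a resolution of $X_0^+$ is injective on $H^2$, and it sends a class in this kernel to a combination of divisors over $\Sing X_0$. By the negativity lemma, that combination is determined by its coefficients on the $n$ divisors of $X_0^+$. Hence $n\ge\dim V$. By Lemma~\ref{lem:rank}, every crepant divisor over $X_0$ lies on $X_0^+$, so $X_0^+$ is terminal.
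\end{proof}

\section{Smoothings}\label{sec:smoothings}

By (A3), $X_0^+$ has isolated hypersurface singularities. We make a further base change of even degree, and choose $\cY$ and $W$ anew. Then $\cX^+$ is singular exactly at the singular points of $X_0^+$, and these are isolated hypersurface singularities in $\CC^5$. We smooth them and close up the result with a cap.

\subsection{A closed symplectic manifold}
Normalize $b_0=0$ by adding a multiple of $Y_0$. Off the exceptional locus of $p$ we then have $\omega=p^*\omega_K+dd^c\varphi$, where $\varphi\to-\infty$ along that locus. Replace $\varphi$ by $\psi(\varphi)$, where $\psi$ is convex, constant near $-\infty$, and equal to the identity above a very negative value. The new form is
\[
(1-\psi')\,\omega_K+\psi'\omega+\psi''\,d\varphi\wedge d^c\varphi ,
\]
which is K\"ahler on $\cX$. This changes $\Omega$ only near the exceptional locus, away from $\Sigma$ and $\cT_0$. Let $\Omega_0$ be the pullback of the result to $\cX^+$. It represents the canonical class, and it is symplectic away from $\pi^{-1}(\Sing X_0)$.

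We make it nondegenerate by Thurston's argument, in the form given in \cite{Gompf}. Cover $X_0$ by open sets of $\cX$ over which $\kappa$ is represented by K\"ahler forms $\vartheta_\alpha$. Arrange that the image of each singular point of $\cX^+$ lies in only one of them. On the smooth locus write $\vartheta_\alpha=\vartheta'+d\lambda_\alpha$ for a fixed closed form $\vartheta'$. Put $\vartheta=\vartheta'+d\sum(\chi_\alpha\circ\pi)\lambda_\alpha$, where $\chi_\alpha$ is a partition of unity. Then $\vartheta$ is K\"ahler near the singular points and is positive on complex lines in $\ker d\pi$. We change it by an exact form, away from $\pi^{-1}(\Sing X_0)$, so that it vanishes on $\cT_0$ and near all orbits. For small $\tau>0$, the form $\Omega_\tau=\Omega_0+\tau\vartheta$ is symplectic on the smooth locus.

Near a singular point, $\cX^+=\{f=0\}\subset\CC^5$ and $\Omega_\tau$ is the restriction of an ambient K\"ahler form. Replace this hypersurface by $\{f=\delta\chi\}$, where $\chi$ is a bump function equal to $1$ near the point and $\delta$ is small. This gives a smooth filling $W^+$. Its deformation class does not depend on small $\tau$ and $\delta$. The inserted Milnor fibers and their boundaries are $2$-connected, so
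\begin{equation}\label{eq:class}
[\Omega_\tau]=-c_1(W^+)+\tau\kappa .
\end{equation}

We claim that $\vartheta$ extends over the cap. The image of $H^*(\cY)$ in $H^*(\Sigma)=H^*(X)\otimes H^*(S^1)$ has half the dimension, by duality, and it maps onto $H^*(X)$ by (A1). So it is the graph of an endomorphism of $H^*(X)$ of degree $-1$. This endomorphism commutes with multiplication by $K_X$. By the hard Lefschetz theorem it vanishes on primitive classes, and hence it is zero, as in \cite{Blanchard}. The class $[\vartheta|_\Sigma]$ lies in this image, as one sees by passing through a common resolution. This proves the claim.

So $\Omega_\tau|_\Sigma$ has a cap for small $\tau$. Let $Z$ be the closed symplectic manifold of (F5), and let $F\in H^2(Z)$ be dual to a fiber of the cap.

\begin{lemma}\label{lem:GW}
The genus zero Gromov--Witten invariants of $Z$ have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
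\item $\langle\pt\rangle_\beta\ne0$ for some class $\beta$ with $F\cdot\beta=1$.
\item A class $A\ne0$ with a nonzero invariant has $F\cdot A\ge0$. If $F\cdot A=0$, then $c_1(A)\le0$, and every invariant of $A$ with an insertion divisible by $F$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For small $\tau$, the form $\Omega_\tau|_\Sigma$ has the same orbits as $\Omega|_\Sigma$. We compare areas as in \cite{LO}. Let $u$ be a cylinder for $\Omega_\tau$. If $\|\partial_su(s,\cdot)\|_{L^2}$ is below a fixed constant, then the loop $u(s,\cdot)$ lies near an orbit, where $\vartheta$ vanishes. For the other values of $s$, the integral of $\vartheta(\partial_su,\partial_\theta u)$ over the loop is at most a constant times $\|\partial_su(s,\cdot)\|^2_{L^2}$ in absolute value. The same bound by the energy holds for bubbles. So $|\int u^*\vartheta|\le C\int u^*\Omega_\tau$, with $C$ independent of $u$ and of small $\tau$.

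For $C\tau<1$ we get $\int u^*\Omega\ge0$. Thus Lemma~\ref{lem:degree} still holds for cylinders. As in Proposition~\ref{prop:canonical}, $\ell_0$ is a multiple of $\ev$, now over the Novikov field. Let $\sigma$ be the cycle of all planes in $W^+$. By Proposition~\ref{prop:model}(ii), the lowest term of $\ell_0(\sigma)$ comes from $D_{x_0}$ alone. So $\ev(\sigma)\ne0$, and (F5) gives the claim.

(ii) Use an almost complex structure for which the cap fibers holomorphically and one fiber contains no spheres. By positivity of intersections, $F\cdot A\ge0$. If $F\cdot A=0$, then a curve in the class $A$ misses that fiber, which gives the last assertion. Such a curve lies in a fiber of the cap or in $W^+$. By \eqref{eq:class} and deformation invariance, $-c_1(A)+\tau\kappa\cdot A>0$ for all small $\tau$. So $c_1(A)\le0$.
\end{proof}

\subsection{Associativity}
The rest of the argument adapts the methods that Lalonde, McDuff and Polterovich \cite{LMP} and McDuff \cite{McDuff} developed for Hamiltonian bundles. We work over the Novikov completion of the group ring of $H_2(Z;\ZZ)/\text{torsion}$, which is an integral domain. Let $\circ$ be the part of the quantum product that counts classes with $F\cdot A=0$. Put
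\[
\langle x,y,z\rangle=\sum_{F\cdot\beta=1}\langle x,y,z\rangle_\beta\,e^\beta,\qquad S=\langle\pt,F,F\rangle .
\]
By Lemma~\ref{lem:GW}, $S\neq0$ and $(Fx)\circ y=Fxy$. Also $F^2=0$. The terms of $F$-degree one in the associativity relation say that, for even classes,
\begin{equation}\label{eq:WDVV}
\langle x\circ y,z,w\rangle+\langle x,y,z\circ w\rangle=\langle x\circ z,y,w\rangle+\langle x,z,y\circ w\rangle .
\end{equation}

\begin{proposition}\label{prop:smooth}
The threefold $X_0^+$ is smooth, and $X_0^+\to X_0$ contracts no divisor.
\end{proposition}

\begin{proof}
We exclude the two alternatives in turn.

\smallskip\noindent\textbf{Case 1: $X_0^+$ is singular.}
Then $Z$ contains the Milnor fiber of a singular point of $\cX^+$. Let $x\in H^4(Z)$ be dual to a vanishing sphere in it. We have $x^2=\pm2\,\pt$ and $Fx=0$. A correction to $x\circ x$ from a class $A\neq0$ has degree $8-2c_1(A)\ge8$, and in degree $8$ its coefficient is $\langle x,x,1\rangle_A=0$. So $x\circ x=\pm2\,\pt$. Now \eqref{eq:WDVV} for $(x,x,F,F)$ gives $2S=0$, a contradiction.

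\smallskip\noindent\textbf{Case 2: $X_0^+$ is smooth and $\pi$ contracts a prime divisor $D\subset X_0^+$.}
For $y\in H^2(Z)$, let $q(y)=\int Fy^3$ be the cubic form of the fiber, and let $y_m$ be the $m$-th power of $y$ for $\circ$. For degree reasons $y_4=P(y)\,\pt$, where $P$ is a quartic form with coefficients in the Novikov ring. We show that $q$ divides $P$.

Let $\partial_y$ be the derivation $e^\beta\mapsto(y\cdot\beta)e^\beta$, and let $1\le m\le3$. Relation \eqref{eq:WDVV} for $(F,y^m,F,Fy^{3-m})$ gives $\langle Fy^m,F,Fy^{3-m}\rangle=q(y)S$. By the divisor axiom,
\[
\langle Fy^m,y,Fy^{3-m}\rangle=q(y)\,\partial_yS .
\]
Relation \eqref{eq:WDVV} for $(y_m,y,F,Fy^{3-m})$ then gives
\[
\langle y_{m+1},F,Fy^{3-m}\rangle=q(y)\,\partial_yS+\langle y_m,F,Fy^{4-m}\rangle .
\]
Since $\langle y,F,Fy^3\rangle=q(y)\,\partial_yS$, summing over $m$ yields
\[
P(y)\,S=4\,q(y)\,\partial_yS .
\]
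As $S\neq0$, the form $q$ divides the coefficient $P_A$ of each $e^A$ in $P$.

We now compute $P_A$ for $A\ne0$. Only classes with $F\cdot A=c_1(A)=0$ occur. In this case no smoothing was needed, so we can use an almost complex structure that is the given integrable one near $X_0^+$ and is tamed by $\Omega_0$ elsewhere. Curves in such a class have $\Omega_0$-area zero, so they are contracted by $\pi$. Let $\gamma_A\in H^4(Z)$ be dual to the virtual cycle that they sweep out. These cycles lie in the smooth fiber $X_0^+$, which can be pushed off itself, so $\gamma_A\gamma_B=0$. The part of $y\circ y$ in $H^4(Z)$ is $y^2+\sum(y\cdot A)^2\gamma_Ae^A$, and $P(y)$ is the integral of its square. So
\[
P_A(y)=2\,(y\cdot A)^2\int\gamma_A\,y^2 .
\]
At $K=-c_1(Z)$ the linear form $y\cdot A$ vanishes and $q$ does not. So these two forms are coprime. The cubic $q$ must then divide the quadric $\int\gamma_Ay^2$, which is therefore zero. In particular
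\begin{equation}\label{eq:zero}
\int\gamma_A\,K\kappa=0\quad\text{for all such }A.
\end{equation}

By the negativity lemma, $D$ is nonzero in $H^2(X_0^+)=H^2(X)$. The hard Lefschetz theorem on $X$ gives $K\cdot D\neq0$, so $\pi(D)$ is a curve. Let $\mathcal H\subset\cX^+$ be the preimage of a general member of a very ample system $|mK_\cX|$. By Bertini's theorem it is a smooth family of surfaces, and its canonical class is pulled back from $\cX$. The curves in $\mathcal H$ contracted by $\pi$ thus form ADE configurations in the central fiber. There is at least one, because $\mathcal H$ meets $D$. Let $A$ be the class of one of their components.

The line bundle $\mathcal O(\mathcal H)$ is trivial on contracted curves. So the virtual class of $\mathcal H$ is obtained from that of $\cX^+$ by requiring the marked point to lie on $\mathcal H$. Therefore
\[
m\int\gamma_A\,K\kappa=(\kappa\cdot A)\,n_A ,
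\]
where $n_A$ is the sum of the genus zero invariants of the contracted curves of $\mathcal H$ over the classes that map to $A$. We have $\kappa\cdot A>0$, and $n_A>0$ by (A4). This contradicts \eqref{eq:zero}.
\end{proof}

\end{document}
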